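\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Connected components of spaces of \\ mean convex immersed hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Closed locally convex curves in the sphere $\Ss^2$ form three connected components. One consists of the convex curves; the other two are determined by regular homotopy. We prove that the same dichotomy holds for closed immersed hypersurfaces of positive mean curvature in $\RR^{n+1}$, for every $n \ge 2$. The role of convex curves is played by the \emph{Alexandrov} immersions, those which bound an immersed compact manifold. All the others are flexible: each regular homotopy class contains exactly one component of mean convex immersions which are not Alexandrov, and the inclusion of this component is surjective on homotopy groups.

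As an application, we classify mean convex immersed surfaces in $\RR^3$ up to deformation. For every positive genus there are exactly three classes; for the sphere there are exactly two.
\end{abstract}

\section{Introduction}
\label{sect:intro}

Let $M$ be a closed connected manifold of dimension $n \ge 2$. We consider smooth immersions $f: M \to \RR^{n+1}$ together with a unit normal field $w$, the \emph{outer normal}. The mean curvature $H$ is the trace of $dw$ with respect to $df$, so that $H = n$ for the unit sphere. The immersion is \emph{mean convex} if $H > 0$ everywhere. Let $\cI(M)$ be the space of all such co-oriented immersions, with the $C^\infty$ topology, and let $\cH(M) \subset \cI(M)$ be the open subset of mean convex ones. The homotopy type of $\cI(M)$ is given by the theorem of Smale and Hirsch \cite{Hirsch, Smale}. We ask which elements of $\cH(M)$ can be joined inside $\cH(M)$.

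For a curve in $\Ss^2$, the condition $H > 0$ is local convexity. Little \cite{Little} proved that closed locally convex curves form three components: the convex curves, and one further component in each of the two regular homotopy classes. This theorem has been pursued in higher codimension. B.~Shapiro and M.~Shapiro \cite{Shapiro-Shapiro} counted the components for locally convex curves in $\Ss^n$. Goulart and Saldanha \cite{GS} built a CW model for these spaces. They showed that, once convex curves are set aside, a dense open subset of each component has the homotopy type predicted by the h-principle. The full homotopy type is computed in \cite{Saldanha} for $\Ss^2$ and in \cite{AGS} for $\Ss^3$. In these works flexibility comes from loops, and a family which can acquire loops is called \emph{loose}. A notion of the same name was introduced for Engel structures in \cite{CPP}.

Here we keep the codimension equal to one and raise the dimension of the source. An immersion $f \in \cH(M)$ is \emph{Alexandrov} if it extends to an immersion $X \to \RR^{n+1}$ of a compact manifold with $\partial X = M$, with $w$ pointing out of $X$. Let $\cA(M) \subset \cH(M)$ be the set of Alexandrov immersions and let
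\[ \cY(M) = \cH(M) \smallsetminus \cA(M). \]
Our main result says that bounding is the only source of rigidity at the level of components.

\begin{theo}
\label{theo:main}
Let $M$ be a closed connected manifold of dimension $n \ge 2$. The sets $\cA(M)$ and $\cY(M)$ are unions of connected components of $\cH(M)$. The inclusion $\cY(M) \subset \cI(M)$ induces a bijection on connected components and a surjection on all homotopy groups.
\end{theo}

Thus two mean convex immersions which are not Alexandrov can be joined through mean convex immersions if and only if they are regularly homotopic, as co-oriented immersions. Neither is assumed to contain a loop or any other local model. Producing such a model is the main part of the proof.

For surfaces we can also treat the Alexandrov immersions, and Little's count reappears.

\begin{theo}
\label{theo:surfaces}
Let $M$ be a closed connected orientable surface of genus $g$. The space $\cH(M)/\Diff(M)$ of mean convex immersed surfaces in $\RR^3$ has exactly three connected components if $g \ge 1$ and exactly two if $g = 0$. One of them consists of the Alexandrov surfaces. For $g \ge 1$, the other two are distinguished by the Arf invariant.
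\end{theo}

By a theorem of Alexandrov \cite{Alexandrov}, an element of $\cA(M)$ with constant mean curvature is a round sphere. Theorem~\ref{theo:main} therefore has the following consequence, which applies for instance to Wente's tori \cite{Wente}.

\begin{coro}
Two non round elements of $\cH(M)$ with constant mean curvature which are joined in $\cI(M)$ are also joined in $\cH(M)$.
\end{coro}

The closest earlier work is due to Lawson and Michelsohn. In \cite{LM1} they attach handles of codimension at least two to mean convex hypersurfaces, and in \cite{LM2} they approximate immersions by mean convex ones. The existence part of Theorem~\ref{theo:main} is in the spirit of \cite{LM2}. We know of no earlier form of the uniqueness part. For \emph{embedded} mean convex spheres and tori in $\RR^3$ the components were found by Buzano, Haslhofer and Hershkovits \cite{BHH1, BHH2}, using mean curvature flow with surgery.

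Our proof uses no flow, but borrows several ideas. Spreading a loop over the hypersurface imitates the add-loop procedure of \cite{Saldanha, Saldanha-Shapiro, GS} and Eliashberg's treatment of folds \cite{Eliashberg}. Morse theory for mean convex domains goes back to Sha and Wu \cite{Sha, Wu}. Our way of crossing a critical level is modeled on the theory of Stein manifolds \cite{CE}. Filling an immersion level by level is used by Gromov \cite{Gromov} under stronger convexity assumptions. The invariance of the Alexandrov property is familiar from the study of surfaces of constant mean curvature; see \cite{HKS}.

\smallskip

In Section~\ref{sect:creases} we introduce hypersurfaces with creases and explain how to round them. In Section~\ref{sect:loose} we define loose hypersurfaces and classify them. In Section~\ref{sect:handles} we show that looseness passes from the bottom to the top of a cobordism with mean convex levels. In Section~\ref{sect:fillings} we try to fill a given immersion, and find that this can fail in only two ways. In Section~\ref{sect:proof} we see that each failure yields a loose hypersurface, and we prove Theorem~\ref{theo:main}. Theorem~\ref{theo:surfaces} is proved in Section~\ref{sect:surfaces}. Section~\ref{sect:final} lists what remains open.

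\section{Creases and fronts}
\label{sect:creases}

Hypersurfaces are immersed and co-oriented. Unless they are given on a ball, they are closed but possibly disconnected. We write $\Sigma_0 \sim \Sigma_1$ if there is a path of mean convex hypersurfaces from $\Sigma_0$ to $\Sigma_1$. We often describe a deformation by its images. A parametrization of the initial hypersurface, or family, is then carried along by writing nearby hypersurfaces as graphs.

The graph of $u: \RR^n \to \RR$, with upward outer normal, is mean convex if and only if
\begin{equation}
\label{eq:graph}
A(\nabla u) : \nabla^2 u < 0, \qquad A(P) = I - \frac{P \otimes P}{1 + |P|^2},
\end{equation}
where $A : B = \tr(AB)$. The matrix $A(P)$ is positive definite.

A \emph{slow cutoff} is a smooth function $\chi: \RR^d \to [0,1]$, equal to $1$ near $0$, such that both the diameter of its support and $\sup\,(|x| |\nabla\chi| + |x|^2 |\nabla^2\chi|)$ are as small as needed. A slowly varying function of $\log|x|$ will do. If $m$ is smooth with $m(0) = 0$ and $\nabla m(0) = 0$, then
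\begin{equation}
\label{eq:slow}
\nabla(\chi m) = \chi \nabla m + o(1)|x|, \qquad \nabla^2(\chi m) = \chi \nabla^2 m + o(1),
\end{equation}
where $o(1)$ is made uniformly small by the choice of $\chi$.

A \emph{weak immersion} is a co-oriented immersion of class $C^{1,1}$. A compact family of weak immersions is required to be continuous in $C^1$ and bounded in $C^{1,1}$. It is mean convex if $H \ge h$ almost everywhere, for a single constant $h > 0$.

\begin{lemma}
\label{lemma:smoothing}
Let $(f_k)$ be a compact mean convex family of weak immersions.
\begin{enumerate}
\item The family is a $C^1$ limit of smooth families, with a uniform $C^{1,1}$ bound and a uniform positive lower bound for $H$.
\item Fix such bounds and a smooth function $\chi$ with values in $[0,1]$. If weak immersions $f'_k$ obey these bounds and are sufficiently $C^1$ close to $f_k$, then the family $(1 - t\chi) f_k + t\chi f'_k$, $t \in [0,1]$, is mean convex.
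\end{enumerate}
\end{lemma}

\begin{proof}
In coordinates, $H = -\sum g^{ij} \langle \partial_i\partial_j f, w \rangle$. This is linear in the second derivatives, with coefficients continuous in the first derivatives. A lower bound for $H$ thus survives, up to a small error, any averaging of $C^1$ close maps with bounded second derivatives. Derivatives of cutoff functions only multiply terms which are $C^1$ small. This proves the second item. For the first, mollify in charts and patch.
\end{proof}

The relation $\sim$ may therefore be tested on weak immersions. The second item also allows us to smooth one region at a time.

A \emph{front} is a pair $(F,w)$ of continuous maps to $\RR^{n+1}$ and $\Ss^n$ such that, for some $\delta_0 > 0$, the \emph{parallels} $F + \delta w$, $0 < \delta \le \delta_0$, are weak immersions with outer normal $w$, after reparametrization. They must form a family in the above sense on each compact interval of values of $\delta$. In a compact family of fronts, $\delta_0$ is required to be uniform. A front is mean convex if its parallels are. Weak immersions are fronts, and $\sim$ extends to mean convex fronts by taking parallels.

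Our fronts will come from corners. A \emph{creased immersion} consists of a continuous map $g$ from an $n$-manifold to $\RR^{n+1}$, a properly embedded two-sided hypersurface $N$ of the domain (the \emph{crease}), and a smooth \emph{angle} $\theta: N \to (0,\infty)$. On the manifold cut along $N$ (the \emph{sheets}), $g$ is a co-oriented immersion, smooth up to the boundary. At a point of $N$, let $w_\pm$ be the two outer normals. Let $\tau_\pm$ be the two unit conormals, both pointing from the side $-$ to the side $+$. We require
\[ w_+ = \cos\theta\; w_- + \sin\theta\; \tau_-, \qquad \tau_+ = -\sin\theta\; w_- + \cos\theta\; \tau_-. \]
A creased immersion is mean convex if $H > 0$ on the closed sheets.

\begin{example}
An angle $\theta < \pi$ is an ordinary convex corner. An angle $\theta \in (\pi, 2\pi)$ is a concave corner at which the normal turns the long way round. If $g$ is a smooth immersion, we may take any $N$ and $\theta = 2\pi$. A \emph{curl} is a mean convex creased immersion of this last kind, defined on a ball, with $N$ an equatorial disc.
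\end{example}

Let $r \ge 0$ be a continuous function, smooth on the sheets, with small $C^2$ norm. We define the \emph{rounding} $g_r = g + r\omega$. On the sheets, set
\[ \omega = \sqrt{1 - |\nabla r|^2}\; w - \nabla r. \]
At a point of $N$, the two values of $\omega$ lie on the circle of unit vectors whose component tangent to $g(N)$ is $-\nabla(r|_N)$. We insert a \emph{band} $N \times [0,1]$ between the sheets. Across the band, $\omega$ runs along this circle from the first value to the second, through an angle close to $\theta$.

\begin{lemma}
\label{lemma:rounding}
For a compact family of creased immersions there exists $\epsilon_0 > 0$ such that, if $r > 0$ and $\|r\|_{C^2} \le \epsilon_0$, then $g_r$ is a weak immersion with outer normal $\omega$. If $g$ is mean convex, so is $g_r$.
\end{lemma}

\begin{proof}
Everywhere $\langle \omega, dg_r \rangle = \langle \omega, dg \rangle + dr = 0$. On the sheets, $(g_r,\omega)$ is $C^1$ close to $(g,w)$, so the mean curvatures are close.

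On the band, let $\vartheta$ be the angular coordinate. We have $\partial_\vartheta g_r = r\,\partial_\vartheta\omega$, which gives a principal curvature $1/r$. In the directions of $N$, $dg_r$ is close to $dg$ and $d\omega$ is bounded. The band is thus immersed, its other principal curvatures are bounded, and $H \ge 1/r - C$.

Along their common boundary, a sheet and the band have the same normal. They lie on opposite sides of this boundary, since $\partial_\vartheta\omega$ is close to $\tau_\pm$ there. Their union is therefore a $C^1$ hypersurface with bounded curvature.
\end{proof}

Notice that $g_{r+\delta}$ is a parallel of $g_r$. Hence $g_r$ is a front for all $C^2$ small $r \ge 0$, and in particular $g = g_0$ is a front. If a mean convex front is given by a creased immersion in some region, a compactly supported mean convex deformation of that creased immersion does not change its class.

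\begin{rem}
\label{rem:collapse}
The constant $\epsilon_0$ does not depend on the distance between creases. We may thus let two creases move smoothly until the strip between them has zero width over some closed set. For fixed small $\delta$ the roundings $g_\delta$ converge in $C^1$ with uniform bounds, so the limit is a front in the same class. Over the interior of the closed set it has a single crease, whose angle is the sum of the two angles.
\end{rem}

\begin{lemma}
\label{lemma:crack}
Let $g$ be a mean convex creased immersion and let $p \in N$ satisfy $\pi < \theta(p) < 2\pi$. There is a mean convex deformation of $g$, supported near $p$, whose end contains a curl.
\end{lemma}

\begin{proof}
Near $p$, write $g$ as a graph over the hyperplane orthogonal to $w_- + w_+$. It has the form $u(\xi) = u_0 + |d|$, with $u_0$ and $d$ smooth, $N = \{d = 0\}$, $\nabla u_0(0) = 0$ and $\nabla d(0) \ne 0$. Both sheets have the same matrix $A_0 = A(\pm\nabla d(0))$ at the origin. Put $s = |A_0^{-1/2}\xi|$, so that
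\[ A_0 : \nabla^2 v = v'' + (n-1) v'/s \]
for any function $v = v(s)$. We first create a slight convex cone and then use its curvature to flatten the corner.

Choose small $\eta, s_2 > 0$ and then a much smaller $s_1 > 0$. Choose next a slow cutoff $\chi$ supported in $\{s < s_1\}$, and finally $s_0 > 0$ such that $\chi = 1$ on $\{s \le s_0\}$. Let $v$ be a smooth function of $s^2$, with $-\eta \le v' \le 0$, such that:
\begin{itemize}
\item $v'' \le 0$ and $|v'| \ge \eta s/s_0$ on $[0,s_0]$, and $v' = -\eta$ on $[s_0,s_1]$;
\item $0 \le v'' \le |v'|/(2s)$ on $[s_1,s_2]$, with equality on the right for $s \ge 2s_1$;
\item $v = 0$ for $s \ge 2s_2$, and the $C^2$ norm of $v$ on $[s_2, 2s_2]$ is $O(\sqrt{s_1})$.
\end{itemize}

We claim that $u + tv$ satisfies \eqref{eq:graph} for $t \in [0,1]$. Since $\eta$ is small, $A : \nabla^2 u$ stays below a negative constant, where $A = A(\nabla u + t\nabla v)$. For $s \le s_1$ the function $v$ is concave in $\xi$, so $A : \nabla^2 v \le 0$. For $s_1 \le s \le s_2$ we have $A_0 : \nabla^2 v \le -|v'|/(2s)$, because $n \ge 2$, and $|\nabla^2 v| \le C|v'|/s$. As $A$ is close to $A_0$, again $A : \nabla^2 v \le 0$. For $s \ge s_2$ the perturbation is $C^2$ small. This proves the claim.

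Now use $u_0 + (1 - t\chi)|d| + v$, $t \in [0,1]$. Only the region $s \le s_1$ is affected. Gradients stay bounded there, so $A : \nabla^2 v \le -c\eta/\max(s,s_0)$. The remaining terms contribute at most $C + o(1)/s$, and the second summand is absent for $s \le s_0$. Since $s_1 \ll \eta$, inequality \eqref{eq:graph} holds. For $t = 1$ the graph is smooth near the origin, and the angle there is $2\pi$.
\end{proof}

\section{Loose hypersurfaces}
\label{sect:loose}

A \emph{curled disc} is a smooth mean convex immersion of a closed $n$-disc $D$ which can be deformed, through mean convex fronts and with support in the interior of $D$, into a front of the following kind. There is a connected open set $\Omega \subset D$, containing $\partial D$, on which the front is a smooth immersion carrying a non empty crease of angle $2\pi$. We collapse the band when regarding $\Omega$ as the domain of this immersion.

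A mean convex hypersurface or front $\Sigma$ is \emph{loose} if $\Sigma \sim \Sigma'$ for some smooth $\Sigma'$ which contains a curled disc.

\begin{lemma}
\label{lemma:curl}
Curled discs exist, and a mean convex front which contains a curl is loose.
\end{lemma}

\begin{proof}
Let the curl $g$ be defined near $\overline{B_4}$, where $B_j \subset \RR^n$ is the open ball of radius $j$. Take the parallel at a small distance $\epsilon$. By Lemma~\ref{lemma:smoothing} we can smooth it in two stages. The first leaves the part over $B_2$ unchanged. The second is supported over $B_3$. Let $D$ be a disc whose interior contains the part over $\overline{B_3}$.

To see that $D$ is curled, undo the second stage. Then change the radius linearly from $\epsilon$ to $\epsilon\rho$, where $\rho$ is a fixed smooth function with values in $[0,1]$, equal to $0$ on $B_1$ and to $1$ outside $B_{3/2}$. For small $\epsilon$, Lemma~\ref{lemma:rounding} shows that this is a family of mean convex fronts. Let $\Omega$ be the complement in $D$ of the closed piece of band over $N \cap (\overline{B_3} \smallsetminus B_1)$. The construction is local, so any curl yields a curled disc.
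\end{proof}

\begin{prop}
\label{prop:flex}
Let $M$ be connected, let $D \subset M$ be a closed disc and let $E \subset M \smallsetminus D$ be a finite union of disjoint closed discs. Let $(f_k)_{k \in K}$ be a compact family in $\cI(M)$, mean convex on $E$. Assume that the $f_k|_D$ are obtained from one curled disc by a continuous family of rigid motions. Let $K_0 \subset K$ be a compact set on which $f_k \in \cH(M)$. Then there is a homotopy $(f_{k,s})$ in $\cI(M)$, constant on $E$, such that $f_{k,0} = f_k$ and
\[ f_{k,s} \in \cH(M) \quad\text{whenever } s = 1 \text{ or } k \in K_0. \]
\end{prop}

\begin{proof}
Let $Q \subset M \smallsetminus (D \cup E)$ be a compact set outside which all $f_k$ have $H \ge h > 0$. We correct the mean curvature on $Q$ by many small dents, each with a concave corner at its bottom.

Let $\zeta$ be a bump function on $\RR^n$, equal to $1$ near $0$ and supported in $\{|\xi| < \frac14\}$. For small $\kappa > 0$, the function
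\[ \varphi(\xi) = 4 - |\xi|^2 - \kappa\,\zeta(\xi)\,|\xi_n| \]
has no critical point on either closed half space $\{\pm\xi_n \ge 0\}$. Put $b = e^{-L/\varphi}$ for $|\xi| < 2$ and $b = 0$ elsewhere. For an elliptic operator $\mathcal{P}$ with principal part $a$ and no term of order zero, we have on each half ball
\[ \mathcal{P} b = b \left( (L^2\varphi^{-4} - 2L\varphi^{-3})\, a(\nabla\varphi,\nabla\varphi) + L\varphi^{-2}\, \mathcal{P}\varphi \right). \]
Given uniform bounds on the coefficients and the ellipticity, a large $L$ therefore gives $\mathcal{P} b \ge 0$ everywhere and $\mathcal{P} b \ge c > 0$ for $|\xi| \le 1$.

Fix a Riemannian metric on $M$ and a maximal $\sigma$-separated set $\{p_i\} \subset Q$. With normal coordinates $\xi^{(i)}$ at $p_i$, define
\[ u = \Lambda\sigma^2 \sum_i b(\xi^{(i)}/\sigma). \]
The supports have bounded overlap. For fixed $\Lambda$ and $\sigma \to 0$, the $C^1$ norm of $u$ is thus $O(\sigma)$ and its one-sided second derivatives are bounded. The function $u$ is smooth off the pairwise disjoint $(n-1)$-discs
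\[ N_i = \{ \xi^{(i)}_n = 0,\ |\xi^{(i)}| \le \sigma/4 \}. \]
Let $\Delta_k$ be the Laplacian of the metric induced by $f_k$. Applying the previous paragraph to the rescaled operators $\Delta_k$, we get $\Delta_k u \ge 0$ everywhere and $\Delta_k u \ge c\Lambda$ on $Q$. Moreover, for $t \in [0,1]$,
\begin{equation}
\label{eq:dent}
H(f_k - t u w_k) = H(f_k) + t\Delta_k u + O(\sigma).
\end{equation}
Choose $\Lambda$ large and then $\sigma$ small. The right hand side is then positive for $t = 1$, and for all $t$ if $k \in K_0$.

We now perform three deformations. First, deform $D$ as in the definition of a curled disc. On the connected manifold $\Omega' = \Omega \cup (M \smallsetminus (D \cup E))$ we obtain smooth immersions with a crease $N \ne \varnothing$ of angle $2\pi$. Second, move $N$ by a compactly supported isotopy of $\Omega'$ until it contains all the $N_i$ in its interior. This is possible since $n \ge 2$: choose disjoint small discs in $N$ and carry them to slight enlargements of the $N_i$. The underlying immersions do not change in this step. Third, apply the deformation in \eqref{eq:dent}. Its corners lie in $N$, so it is a family of creased immersions with angles close to $2\pi$.

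Take the parallels of these fronts at a small distance and smooth them. This gives the required homotopy, except for a change near $E$ which is $C^2$ small and can be cut off.
\end{proof}

We use the covering homotopy theorem of Smale and Hirsch \cite{Hirsch, Smale} in two forms. Restriction of immersions $M \to \RR^{n+1}$ to a finite union of disjoint closed discs is a Serre fibration. So is the map sending an immersion of a $k$-disc, $k \le n$, to its $1$-jet along the boundary. Recall also that the space of immersions of an oriented $n$-disc is weakly equivalent to any one of its orbits under orientation preserving rigid motions. In particular, a curled disc can be inserted in any immersion by a regular homotopy which fixes finitely many other discs.

\begin{coro}
\label{coro:unique}
Let $M$ be connected. If $f_0, f_1 \in \cH(M)$ are loose and are joined by a path $(f_t)$ in $\cI(M)$, then they are joined in $\cH(M)$.
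\end{coro}

\begin{proof}
We may assume that $f_i$ has a curled disc $D_i$. After reparametrizing by an isotopy, $D_0 \cap D_1 = \varnothing$. The map $(s,t) \mapsto (f_s|_{D_0}, f_t|_{D_1})$ on the triangle $0 \le s \le t \le 1$ has a lift to $\cI(M)$ along the diagonal. Extend the lift to the triangle. Its value $f$ at $(0,1)$ is homotopic to $f_0$ relative to $D_0$ and to $f_1$ relative to $D_1$. Insert a third curled disc in $f$ and apply Proposition~\ref{prop:flex} with $E = D_0 \cup D_1$: we may thus assume that $f$ is mean convex. The same proposition with $K = [0,1]$ and $K_0 = \{0,1\}$ now joins $f$ to $f_0$, and $f$ to $f_1$, in $\cH(M)$.
\end{proof}

\section{Handles}
\label{sect:handles}

Let $W$ be an $(n+1)$-manifold immersed in $\RR^{n+1}$, with the induced flat metric. A smooth function $\psi$ on $W$ is \emph{admissible} if $\nabla^2\psi$ has positive trace on every tangent hyperplane. This condition is open and convex. The regular levels of such a function are mean convex, with outer normal $\nabla\psi/|\nabla\psi|$. Conversely, if $u$ has no critical points and mean convex levels on a compact set, then $e^{\lambda u}$ is admissible there for large $\lambda$.

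The Hessian of an admissible function has at least two positive eigenvalues, so nondegenerate critical points have index at most $n-1$. We call such a point \emph{round} if near it, in orthonormal affine coordinates $(x,y)$,
\[ \psi = \text{const} + a|y|^2 - \langle Bx, x \rangle, \qquad a > 0, \quad B > 0. \]
Any nondegenerate critical point can be made round by a local change. Indeed, normalize its value to $0$, and let $q$ be the quadratic form obtained from the quadratic part of $\psi$ by raising all positive eigenvalues to the largest one. By \eqref{eq:slow}, $\psi + \chi\,(q - \psi)$ is admissible and has no new critical points if $\chi$ is a slow cutoff.

The aim of this section is the following result.

\begin{prop}
\label{prop:cobordism}
Let $\psi$ be admissible, let $a < b$ be regular values, and assume that $\psi^{-1}[a,b]$ is compact. If the level $\psi^{-1}(a)$ is loose, so is $\psi^{-1}(b)$.
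\end{prop}

We postpone the proof until we have a construction of thin handles. Let $\Delta$ be a compact immersed submanifold of codimension $m \ge 2$. Let $T$ be its normal disc bundle of small radius $r_1$, with the flat metric, and let $r$ be the distance to $\Delta$ in $T$. Fix a smooth non decreasing function $\ell \le 0$ on $(0,r_1]$, vanishing near $r_1$ and equal to $\log r + \text{const}$ near $0$.

\begin{lemma}
\label{lemma:log}
Let $h$ be a smooth function on $T$, negative over $\partial\Delta$. Assume that at each point $x$ of $h^{-1}(0)$ one of the following holds:
\begin{enumerate}
\item the level is regular and mean convex at $x$, and $\nabla h(x)$ is tangent to $\Delta$ if $x \in \Delta$;
\item $h$ is admissible near $x$, and $x$ is a round critical point near which $\Delta = \{y = 0\}$.
\end{enumerate}
Then, for small $\delta > 0$, the zero set of $h_\delta = h + \delta\ell(r)$ is a compact regular mean convex hypersurface in $T \smallsetminus \Delta$, equal to $h^{-1}(0)$ near $r = r_1$.

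The bound on $\delta$ is uniform for compact families $(\Delta,h)$ in which only the first case occurs. It is also uniform for a family $h - s$, with $s$ in a compact interval, if each member satisfies the hypotheses.
\end{lemma}

\begin{proof}
The zero set lies in $\{h \ge 0\}$ and stays away from $\Delta$, so it is compact. Let $e = \nabla r$. Let $\Pi$ be the projection onto the orthogonal complement of $e$ in the normal space of $\Delta$. We have $\nabla^2 r = \Pi/r + O(1)$. Hence, for a unit vector $\nu$,
\begin{equation}
\label{eq:log}
\tr_{\nu^\perp} \nabla^2 (\delta\log r) = \frac{\delta}{r^2} \left( m - 2 + \langle \nu, e \rangle^2 - |\Pi\nu|^2 + O(r) \right).
\end{equation}
We must show that, on the zero set, $\nabla h_\delta \ne 0$ and $\tr_{\nu^\perp}\nabla^2 h_\delta > 0$ for $\nu = \nabla h_\delta/|\nabla h_\delta|$. Suppose this fails along a sequence with $\delta \to 0$. We may assume that the points converge to some $x$, that the parameters of the family converge, and that $\delta/r \to \mu \in [0,\infty]$.

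If $x \notin \Delta$, then $h_\delta \to h$ in $C^2$ near $x$, a contradiction. So $r \to 0$, and $\nabla h_\delta = \nabla h + (\delta/r)e$. If $\mu = \infty$, then $\nu - e \to 0$ and \eqref{eq:log} tends to $+\infty$, again a contradiction.

If $\mu < \infty$, then $\delta\log r \to 0$. Thus $h(x) = 0$ and $\nabla h(x)$ is tangent to $\Delta$. For $\mu > 0$ it follows that $\Pi\nu \to 0$ while $\langle \nu, e \rangle$ has a positive limit, and \eqref{eq:log} tends to $+\infty$.

There remains $\mu = 0$. If $x$ is a round critical point, then $\langle \nabla h_\delta, e \rangle > 0$ and $\Pi\nu = 0$ near $x$, and the term $O(r)$ is absent. So \eqref{eq:log} is non negative, and admissibility gives a contradiction. If $x$ is regular, then $\nu$ tends to the normal of the level, so $\tr_{\nu^\perp}\nabla^2 h$ has a positive limit. The normal component of $\nabla h|_\Delta$ vanishes on the regular zero set of $h|_\Delta$. Therefore
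\[ |\Pi\nu| \le C(r + |h|) \le C'(r + \delta|\log r|). \]
Since $\delta/r \to 0$, the negative part of \eqref{eq:log} tends to zero. This is the last contradiction.
\end{proof}

Let $\Sigma$ be a smooth mean convex hypersurface. A \emph{core} is an immersed $k$-disc, $1 \le k \le n-1$, bounded by the image of an embedded sphere $P \subset \Sigma$ and leaving it in the direction of the outer normal. Extend the core slightly across $\Sigma$ to a disc $\Delta$. Choose a function $h$ near $\Delta$ which is positive on the interior of the core and, near $P$, is a defining function of $\Sigma$ increasing outwards. For small $r_1$, the set $h^{-1}(0) \subset T$ is a neighborhood of $P$ in $\Sigma$. Replacing it by $h_\delta^{-1}(0)$ gives a mean convex hypersurface. We say that it is obtained by \emph{attaching a handle}.

The possible functions $h$ form a convex set. By the uniformity in Lemma~\ref{lemma:log}, the class of the result depends only on the deformation class of $\Sigma$ together with its core. This is a version of the construction in \cite{LM1}. Its advantage for us is the next lemma.

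\begin{lemma}
\label{lemma:crossing}
Let $\psi$, $a$ and $b$ be as in Proposition~\ref{prop:cobordism}, without the looseness assumption. Suppose that $\psi^{-1}[a,b]$ contains a single critical point, round and of index $k \ge 1$. Then $\psi^{-1}(b)$ is in the class of $\psi^{-1}(a)$ with a handle attached along the descending disc of $\nabla\psi$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the descending disc, continued slightly below $a$. Take $r_1$ so small that $T$ embeds in $W$, that $\psi < b$ on $T$, and that $\psi < a$ over $\partial\Delta$. Since $\nabla\psi$ is tangent to $\Delta$, Lemma~\ref{lemma:log} applies to $h = \psi - s$, $s \in [a,b]$. Extend $\ell(r)$ by zero outside $T$. The hypersurfaces $\{\psi + \delta\ell(r) = s\}$ are closed, regular and mean convex. For $s = b$ we have $\psi^{-1}(b)$. For $s = a$ we have $\psi^{-1}(a)$ with the handle attached.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cobordism}]
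We may assume that $\psi$ is Morse, with round critical points and distinct critical values. It suffices to treat a single critical point. Index $0$ merely adds a small sphere. Otherwise, let $P \subset \psi^{-1}(a)$ be the boundary of the descending disc. Take a mean convex path from $\psi^{-1}(a)$ to a hypersurface with a curled disc. After reparametrizing by an isotopy, the curled disc is disjoint from $P$. By the covering homotopy theorem the core can be carried along the path. A thin handle attached at the end of the path leaves the curled disc intact. Now apply Lemma~\ref{lemma:crossing}.
\end{proof}

\section{Fillings}
\label{sect:fillings}

Let $f$ be a proper co-oriented immersion of codimension one in $\RR^d$. A \emph{filling} of $f$ over an open set $U$ is a manifold $X$ with boundary $f^{-1}(U)$, together with a proper immersion $F: X \to U$ which extends $f$, with $w$ pointing out of $X$. The number of preimages under $F$ is locally constant off the image of $f$.

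Write points of $\RR^d$ as $(x',z)$, and let $X$ be a filling over $\{z < c\}$. We assume that $x'$ is bounded on the images of $f$ and $F$. We also assume that $z \circ f$ has at most one critical point with value $c$, that this point is nondegenerate, and that no other sheet passes through its image.

Let $q$ be a point with $z(q) = c$. Let $B$ be a small round ball about $q$ or, if $q$ is the critical point, a small box in Morse coordinates. Put $B^- = B \cap \{z < c\}$. Each sheet $S_i$ of $f$ through $q$ divides $B$ in two. Let $O_i$ be its closed outer side, and put $O_i^- = O_i \cap B^-$.

Glue each $O_i^-$ to $F^{-1}(B^-)$ along $S_i \cap B^-$. The result maps to $B^-$ by a proper local diffeomorphism, so it is a disjoint union of copies of $B^-$. The sets $O_i^-$ are disjointly embedded in this union. We call $q$ \emph{unobstructed} if each $O_i^-$ is non empty and lies in a single copy, with different copies for different $i$.

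\begin{lemma}
\label{lemma:extend}
If every point of $\{z = c\}$ is unobstructed, then $X$ extends to a filling over $\{z < c'\}$ for some $c' > c$.
\end{lemma}

\begin{proof}
To extend over $B$, take the same number of copies of $B$ and remove the interior of each $O_i$ from the corresponding copy. Let $q' \in B$ be a point of the level other than the critical point. Each component of the germ of this extension over $q'$ is a ball or a half ball. It meets $\{z < c\}$ in a non empty connected set, and is determined by that set. Two such local extensions are thus canonically isomorphic near $q'$.

The filling is empty for large $|x'|$. Cover the remaining compact part of the level by finitely many sets $B$, with the critical point in the closure of only one. After shrinking, the local extensions patch together over a neighborhood of the level.
\end{proof}

If $S_i$ is transversal to the level, then $O_i^-$ is non empty and connected. If all the sheets are transversal, $q$ can therefore be obstructed only when two of the sets $O_i^- \subset B^-$ are disjoint.

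\begin{prop}
\label{prop:invariant}
The set $\cA(M)$ is a union of connected components of $\cH(M)$.
\end{prop}

\begin{proof}
Let $(f_t)_{t \in \RR}$ be a smooth path in $\cH(M)$, constant for $t \le 0$, with $f_0$ Alexandrov. Consider its trace in $\RR^{n+1} \times \RR$, with $z = t$. There are no critical points, and there is a product filling over $\{t < 0\}$.

The open outer sides of two mean convex sheets through a point always meet. Otherwise the sheets would be graphs $u_1 \le u_2$ over a common tangent hyperplane, with outer normals pointing down and up respectively. At the point of contact $u_2 - u_1$ would have a minimum and a negative Laplacian, which is absurd.

It follows that, on any level, any two sets $O_i^-$ meet. So no point is obstructed, and by Lemma~\ref{lemma:extend} a maximal extension of the filling is defined for all $t$. It is empty far from the trace. Its slices are thus compact fillings of the $f_t$.
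\end{proof}

From now on $d = n+1$, and we use the global coordinates $x' = (x_1, \ldots, x_n)$ and
\[ z = x_{n+1} - |x'|^2. \]
The regions $\{z \ge c\}$ are strictly convex. Call $f \in \cH(M)$ \emph{generic} if any two sheets meet transversally, $z$ is a Morse function both on $M$ and on the manifold of double points, all these critical points have distinct values, and no further sheet passes through any of them. Generic immersions are dense, by multijet transversality.

\begin{lemma}
\label{lemma:obstruction}
Let $f \in \cY(M)$ be generic. There exist $c_\ast$, a filling $X$ over $\{z < c_\ast\}$ with bounded image, and a point $q$ with $z(q) = c_\ast$, of one of the following kinds.
\begin{description}
\item[Wedge.] Exactly two sheets pass through $q$, both transversal to the level. On their intersection $L$, the function $z$ has a nondegenerate minimum at $q$. The sets $O_1^-$ and $O_2^-$ lie in the same copy of $B^-$.
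\item[Saddle.] The point $q$ is a critical point of $z \circ f$ of index $1$, with $w$ pointing towards increasing $z$. The two components of $O_1^-$ lie in different copies of $B^-$.
\end{description}
\end{lemma}

\begin{proof}
Start with the empty filling below $f(M)$ and take a maximal extension, over $\{z < c_\ast\}$. It is empty outside a coordinate box containing $f(M)$. If $c_\ast$ exceeded the maximum of $z \circ f$, the filling would be compact and $f$ would be Alexandrov. So $c_\ast$ is finite, and by Lemma~\ref{lemma:extend} some point $q$ of that level is obstructed.

If $q$ is not a critical point, two sets $O_i^-$ lie in the same copy and are disjoint. The intersection $L$ of their sheets then avoids $B^-$, so $z|_L$ has a minimum at $q$. By genericity we have a wedge.

If $q$ is a critical point, there is a single sheet. If $w$ points towards decreasing $z$, then $O_1^-$ is non empty and connected, which is excluded. Otherwise $O_1^-$ has the homotopy type of $\Ss^{j-1}$, where $j$ is the index. Write the sheet and the level as graphs $\phi$ and $\kappa$ over their common tangent hyperplane, with $w$ upward. At $q$, the Laplacian of $\phi$ is negative and $\kappa$ is convex. Hence $j \ge 1$. Since $q$ is obstructed, $j = 1$ and we have a saddle.
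\end{proof}

\section{Proof of Theorem~\ref{theo:main}}
\label{sect:proof}

Let $f$, $X$ and $c_\ast$ be as in Lemma~\ref{lemma:obstruction}. For a regular value $c < c_\ast$ of $z \circ f$, define the \emph{cut}
\[ \Sigma_c = f^{-1}(\{z \ge c\}) \cup F^{-1}(\{z = c\}). \]
We call the second piece the \emph{floor}, and co-orient it towards decreasing $z$. The cut is a closed mean convex creased immersion, with angles in $(0,\pi)$.

\begin{lemma}
\label{lemma:cut}
If $\Sigma_c$ is loose, then $f$ is loose.
\end{lemma}

\begin{proof}
Fix $c' \in (c,c_\ast)$. Glue $F^{-1}(\{z < c'\})$ to a thin two-sided collar $M \times (-\epsilon,\epsilon)$ along their common part. This gives a flat manifold $W$. Let $\varrho$ be the signed distance in the collar, increasing outwards. Its levels are mean convex for small $\epsilon$. Take $R$ larger than the supremum of $|c - z|$ on $W$, and set
\[ u_1 = 2R\varrho/\epsilon, \qquad u_2 = c - z, \qquad u = \max(u_1,u_2), \]
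with $u = u_2$ off the collar. The function $u$ is continuous. The set $\{0 \le u \le R\}$ is the compact union of $F^{-1}(\{z \le c\})$ and $M \times [0,\epsilon/2]$. Its bottom level is $\Sigma_c$, and its top level is a parallel of $f$.

For large $\lambda$ both functions $\psi_i = e^{\lambda u_i}$ are admissible. Let $\psi = G(\psi_1,\psi_2)$, where $G$ is a regularized maximum. That is, $G$ is smooth and convex, its partial derivatives are non negative with sum $1$, and $G = \max$ outside a thin neighborhood of the diagonal. At each point, for some $\alpha \in [0,1]$,
\begin{equation}
\label{eq:max}
\nabla\psi = \alpha\nabla\psi_1 + (1-\alpha)\nabla\psi_2, \qquad \nabla^2\psi \ge \alpha\nabla^2\psi_1 + (1-\alpha)\nabla^2\psi_2.
\end{equation}
So $\psi$ is admissible. By Proposition~\ref{prop:cobordism}, it remains to see that $\Sigma' = \psi^{-1}(1)$ satisfies $\Sigma' \sim \Sigma_c$.

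The two gradients are independent along the crease. By \eqref{eq:max}, $\Sigma'$ is thus a regular level whose principal curvatures satisfy $k_i \ge -C$ and $\sum k_i \ge h > 0$, uniformly as $G \to \max$. Its parallel at distance $\delta$ has principal curvatures $k_i/(1 + \delta k_i)$. Their sum is at least $h/2$ for all $\delta$ up to a uniform $\delta_0$: this is clear if the $k_i$ are bounded, and otherwise the largest one dominates. For fixed small $\delta$, these parallels have uniformly bounded curvature. They converge, locally on each sheet in the Hausdorff sense and hence in $C^1$, to the rounding $(\Sigma_c)_\delta$. Lemma~\ref{lemma:smoothing} completes the proof.
\end{proof}

\begin{prop}
\label{prop:loose}
Every $f \in \cY(M)$ is loose.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:invariant} we may assume that $f$ is generic. We show that $\Sigma_c$ is loose for $c$ close to $c_\ast$. In both cases of Lemma~\ref{lemma:obstruction} the cut has a narrow strip between two creases near $q$, and we collapse it.

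Take orthonormal coordinates $(x,y,v) \in \RR^{n-1} \times \RR \times \RR$ centered at $q$, with $\partial_v$ in the direction of $\nabla z(q)$. The level $\{z = c\}$ is a graph $v = \kappa_c(x,y)$, with $\nabla^2\kappa_c > 0$. Below, $\chi(x)$ is a slow cutoff, which is fixed before $c$ is chosen.

\smallskip

\emph{The saddle.} The sheet is a graph $v = \phi(x,y)$ with upward normal. Let $y$ be the negative direction of the Hessian of $\phi - \kappa_{c_\ast}$. The Morse lemma with parameters gives
\[ \phi - \kappa_c = m_c(x) - \eta_c(x,y)^2, \qquad \partial_y\eta_c > 0. \]
Here $m_{c_\ast}$ has a nondegenerate minimum of value $0$ at the origin, and $m_c > 0$ for $c < c_\ast$. Put $\beta = \sqrt{m_c}$. The cut contains the strip of the graph of $\phi$ over $\{|\eta_c| \le \beta\}$. Since the two components of $O_1^-$ lie in different copies of $B^-$, the two edges of the strip are attached to different sheets of the floor. These are the graphs of $\kappa_c$ over $\{\eta_c \ge -\beta\}$ and over $\{\eta_c \le \beta\}$.

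For $t \in [0,1]$, replace $\beta$ by $\beta_t = (1 - t\chi)\beta$ in this description, and replace $\phi$ by
\[ \phi_t = \kappa_c + \beta_t^2 - \eta_c^2 = \phi - \chi_t m_c, \qquad \chi_t = 1 - (1 - t\chi)^2. \]
The estimates \eqref{eq:slow} hold for $\chi_t$. So $\chi_t m_{c_\ast}$ has small gradient, and its Hessian is positive semidefinite up to a small error. The same is true for $c$ near $c_\ast$. Thus $\phi_t$ satisfies \eqref{eq:graph}. The creases move smoothly up to $t = 1$, and Remark~\ref{rem:collapse} applies.

For $t = 1$ and $x$ near $0$, the two creases coincide and each has angle $\pi$. The two sheets of the floor are then complementary halves of the graph of $\kappa_c$. This is a curl, and Lemma~\ref{lemma:curl} shows that $\Sigma_c$ is loose.

\smallskip

\emph{The wedge.} Let the $x$ directions be tangent to $L$, so that $L = \{ (x, y_L(x), v_L(x)) \}$. Put
\[ m_c(x) = v_L(x) - \kappa_c(x, y_L(x)). \]
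Again $m_{c_\ast}$ has a nondegenerate minimum of value $0$ at the origin, and $m_c > 0$ for $c < c_\ast$. The region of $B^-$ between the two sheets belongs to $X$. So the floor contains the strip of the graph of $\kappa_c$ joining the two sheets. A cross section of the cut is a triangle, two sides of which continue beyond their common vertex on $L$.

For $t \in [0,1]$, raise the strip to the graph of $\kappa_c + t\chi m_c$ and trim the two sheets accordingly. By \eqref{eq:slow} this graph is strictly convex. It has small slope, so it stays transversal to the sheets. It passes below $L$ for $t < 1$. For $t = 1$ it contains the part of $L$ near $q$, and there the strip collapses.

By Remark~\ref{rem:collapse}, we obtain a front in the class of $\Sigma_c$ with a single crease near $q$. Its angle is the sum of two exterior angles of the triangle. This equals $\pi + \alpha$, where $\alpha \in (0,\pi)$ is the angle of the wedge. By Lemmas~\ref{lemma:crack} and~\ref{lemma:curl}, $\Sigma_c$ is loose.

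\smallskip

In both cases, Lemma~\ref{lemma:cut} shows that $f$ is loose.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The first claim is Proposition~\ref{prop:invariant}. Injectivity on components follows from Proposition~\ref{prop:loose} and Corollary~\ref{coro:unique}.

For surjectivity, take any $f \in \cI(M)$ and insert a curled disc $D$. Then push another small disc inwards, along an arc which ends far away. The immersion now has winding number $-1$ about a point $o$ inside the tip of this finger. The homotopy constructed in Proposition~\ref{prop:flex} stays close to the union of $f(M)$ and the trace of the fixed deformation of $D$. It therefore avoids $o$. Its end is mean convex, and is not Alexandrov, because the winding number of an Alexandrov immersion counts preimages in the filling.

Finally, consider a sphere $(f_k)$ in $\cI(M)$ based at a point $f_{k_0} \in \cY(M)$. By Proposition~\ref{prop:loose} we may assume that $f_{k_0}$ has a curled disc $D$. By the covering homotopy theorem we may assume that the $f_k|_D$ differ from $f_{k_0}|_D$ by rigid motions. Proposition~\ref{prop:flex} with $K_0 = \{k_0\}$ moves the sphere into $\cH(M)$, keeping the base point in its component. This proves surjectivity on homotopy groups.
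\end{proof}

\section{Surfaces}
\label{sect:surfaces}

In this section $n = 2$ and surfaces are unparametrized. A core is an immersed arc which leaves the surface along the outer normal at two distinct points. Once the components containing these points are specified, the space of cores is connected. Indeed, the points can be moved freely, and immersed arcs in $\RR^3$ with given $1$-jets at the ends form a connected space, since $\pi_1(\Ss^2) = 0$.

Attaching a handle thus defines two operations on classes of connected mean convex surfaces. We write $\Sigma^+$ if both ends lie on $\Sigma$, and $\Sigma \mathbin{\#} \Sigma'$ if the handle joins two surfaces. Handles with distinct ends can be attached in either order, so
\begin{equation}
\label{eq:commute}
\Sigma^+ \mathbin{\#} \Sigma' \sim (\Sigma \mathbin{\#} \Sigma')^+.
\end{equation}
Let $S_0$ be the round sphere and put $S_{g+1} = S_g^+$.

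\begin{lemma}
\label{lemma:sum}
We have $S_g \mathbin{\#} S_{g'} \sim S_{g+g'}$.
\end{lemma}

\begin{proof}
By \eqref{eq:commute} it suffices to treat $g = g' = 0$. The functions
\[ \psi_s = x_1^4 - 2s x_1^2 + 3x_2^2 + 3x_3^2, \qquad s \in [-1,1], \]
are admissible and have $1$ as a regular value. The function $\psi_1$ has two minima and one saddle, which we can make round. By Lemma~\ref{lemma:crossing}, $\psi_1^{-1}(1) \sim S_0 \mathbin{\#} S_0$. On the other hand, $\psi_{-1}^{-1}(1)$ is strictly convex and hence in the class of $S_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:surfaces}]
Let $f$ be Alexandrov, with filling $X$. Apply the construction in the proof of Lemma~\ref{lemma:cut}, with $c$ above the image of $X$. It gives an admissible function on $X$ with an outer collar attached, whose top level is a parallel of $f$. We may assume that its critical points are round, with distinct values. They have index $0$ or $1$. Index $0$ creates a copy of $S_0$, and index $1$ attaches a handle. By Lemmas~\ref{lemma:crossing} and~\ref{lemma:sum} and induction, each component of each regular level is in the class of some $S_j$. Hence $f \sim S_g$. The surface $S_g$ can be taken embedded, and is then Alexandrov. So the Alexandrov surfaces of genus $g$ form exactly one component.

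By Theorem~\ref{theo:main}, the other components correspond to those of $\cI(M)/\Diff(M)$. A co-orientation amounts to an orientation of $M$. Regular homotopy classes of immersions of $M$ correspond to quadratic refinements of the intersection form on $H_1(M;\mathbb{Z}/2)$, and their orbits under orientation preserving diffeomorphisms are classified by the Arf invariant; see \cite{Pinkall}. There are two orbits for $g \ge 1$ and one for $g = 0$.
\end{proof}

\section{Final Remarks}
\label{sect:final}

We have not determined the homotopy type of $\cY(M)$. For locally convex curves in $\Ss^2$ and $\Ss^3$, the components of non convex curves contain spheres which the h-principle does not predict \cite{Saldanha, AGS}. We do not know whether something similar happens here, or whether $\cY(M) \subset \cI(M)$ is a weak homotopy equivalence. Proposition~\ref{prop:flex} holds with parameters, but our proof of Proposition~\ref{prop:loose} relies on general position.

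For $n \ge 3$ we have also not classified the components of $\cA(M)$. Lemma~\ref{lemma:crossing} shows that each of them contains the boundary of a thin immersed handlebody with handles of dimension at most $n-1$. What is missing is a comparison between different handle decompositions of a filling.

Finally, it is natural to ask whether Theorem~\ref{theo:main} holds with $\Ss^{n+1}$ in place of $\RR^{n+1}$, as it does for Little's curves. Our proof needs a foliation of the ambient space by mean convex hypersurfaces along which to cut, and the sphere has none.

\end{document}
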